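# Strong Gaussian approximation of empirical processes is governed by discrepancy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the polynomial rate at which an empirical process can be coupled with its Gaussian limit, uniformly over distributions, for every bounded function class. For $0\le\beta<1/2$, and up to logarithms, the rate $n^{\beta-1/2}$ is attainable if and only if the combinatorial discrepancy of the class is $O(n^\beta)$. In particular, the Komlós–Major–Tusnády theorem holds with polylogarithmic error in every dimension and for every distribution. The optimal rate for classes of sets of VC dimension $v\ge 2$ is $n^{-1/(2v)}$. The results extend to Kiefer processes, to the bootstrap, and to trimmed means of heavy-tailed, contaminated data.

## 1. Introduction

Let $X_1,X_2,\dots$ be i.i.d. with law $P$, and let $\mathcal F$ be a class of functions. Put
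$$\mathbb G_nf=n^{-1/2}\sum_{i\le n}\big(f(X_i)-Pf\big),$$
and let $G_P$ be the centred Gaussian process with the same covariance.

Resende [28] proves Gaussian approximations for the supremum of trimmed means over finite and VC classes. His work follows Chernozhukov, Chetverikov and Kato [10], who turned to suprema because the available couplings of the whole process deteriorate with the dimension of the data. For suprema over finite classes, the sharp rate was found recently [2, 11].

We return to the original problem: how small can
$$\|\mathbb G_n-G_P\|_{\mathcal F}=\sup_{f\in\mathcal F}|\mathbb G_nf-G_Pf|$$
be made by a coupling? Such a coupling controls all Lipschitz functionals of the process at once.

### Previous results

For the empirical distribution function on $\mathbb R^D$, Komlós, Major and Tusnády (KMT) [22] obtained $n^{-1/2}\log n$ when $D=1$. For the uniform law and $D=2$, Tusnády [32] obtained $n^{-1/2}\log^2n$; see also [7]. For $D\ge3$, the dyadic method gives $n^{-1/(2D)}$ for regular distributions, up to logarithms [24, 29]; see also [21]. Beck [4] showed by discrepancy methods that this rate is optimal for the class of Euclidean balls. For distribution functions, the optimal power of $n$ remained open.

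The table lists the best earlier rates known to me, ignoring logarithms.

| Problem | Earlier rate | This paper |
|---|---|---|
| Distribution function, $D\ge3$ | $n^{-1/6}$ [13] | $n^{-1/2}$ |
| Covering numbers $r^{-\nu}$, $\nu>2$ | $n^{-1/(2+5\nu)}$ [5], then $n^{-1/(6+2\nu)}$ [8] | $n^{-1/\nu}$ |
| Bootstrap for the same classes | $n^{-1/(4+2\nu)}$ [8] | $n^{-1/\nu}$ |
| $d$ bounded functions, any covariance | $d/\sqrt n$ [33, 16] | $\sqrt{d/n}$ |
| Kernel density estimator, bandwidth $h$, $D\ge3$ | $(nh^D)^{-1/D}$ [9] | $(nh^D)^{-1/2}$ |

The hypotheses are not identical. The paper [8] allows unbounded envelopes, and [9] assumes a Lipschitz kernel where we assume a Fourier condition. The recent sharp Wasserstein bounds [17, 30] concern Hilbert norms and eigen-coordinates of the covariance.

### Results

Classes are countable. For the distribution-function and kernel classes below, take rational parameters and extend by (right-)continuity. We assume $n\ge2$, and write $\|\cdot\|_q$ for the $L^q$ norm. The constants $c,C$ are absolute unless subscripts or the text show otherwise. The notation $\tilde O$ hides powers of $\log n$ and constants depending on the class. Define
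$$\Delta_{n,q}(\mathcal F)=\sup_P\ \inf_{\text{couplings}}\big\|\,\|\mathbb G_n-G_P\|_{\mathcal F}\big\|_q,\qquad \Delta_n=\Delta_{n,2},\qquad \Delta_n^*=\Delta_{n,\,2+\log n}.$$
By Markov's inequality, a bound $\Delta_n^*\le r$ gives a coupling whose error exceeds $e^ar$ with probability at most $n^{-a}$, for every $a>0$.

Define $\Delta_n^{\rm seq}$ like $\Delta_n^*$, but for the error
$$n^{-1/2}\max_{k\le n}\Big\|\sqrt k\,\mathbb G_k-\sum_{i\le k}G_P^{(i)}\Big\|_{\mathcal F},$$
where the $G_P^{(i)}$ are independent copies of $G_P$. Their partial sums form the Kiefer process. Finally, the *discrepancy* of the class is
$$\operatorname{disc}_n(\mathcal F)=\max_{m\le n}\ \sup_{x_1,\dots,x_m}\ \min_{\epsilon\in\{\pm1\}^m}\ \sup_{f\in\mathcal F}\Big|\sum_{i\le m}\epsilon_if(x_i)\Big|.$$

**Theorem 1 (characterization).** For every class $\mathcal F$ of measurable functions with values in $[-1,1]$,
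$$\frac1{\sqrt n}\left(\frac{c\operatorname{disc}_n(\mathcal F)}{\log n}-1\right)\ \le\ \Delta_n(\mathcal F)\ \le\ C\sum_{m\in\{n,2n,4n,\dots\}}\frac{\operatorname{disc}_m(\mathcal F)\,(\log m)^{7/2}}{\sqrt m}.$$
Consequently, for $0\le\beta<1/2$,
$$\Delta_n(\mathcal F)=\tilde O(n^{\beta-1/2})\iff\operatorname{disc}_n(\mathcal F)=\tilde O(n^\beta).$$
When these conditions hold, the following two quantities are also $\tilde O(n^{\beta-1/2})$, uniformly in $P$:

- the sequential error $\Delta_n^{\rm seq}(\mathcal F)$;
- the $L^2$ norm of the 2-Wasserstein distance, for $\|\cdot\|_{\mathcal F}$, between $G_P$ and the conditional law of Efron's bootstrap process or of the Gaussian multiplier bootstrap process.

**Theorem 2 (KMT in every dimension).** Let $\mathcal F$ consist of the indicators of the orthants $\{x\in\mathbb R^D:x\le t\}$. Then
$$\Delta_n^*\le C_D\,n^{-1/2}(\log n)^{D+3/2},\qquad \Delta_n^{\rm seq}\le C_D\,n^{-1/2}(\log n)^{D+5/2}.$$
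For every distribution function $F$ on $\mathbb R^D$, the empirical distribution functions $F_n$ can be coupled with one Kiefer process $\mathcal K$ so that
$$\sup_t\big|n(F_n(t)-F(t))-\mathcal K(n,t)\big|=O\big((\log n)^{D+5/2}\big)\quad\text{a.s.}$$
Conversely, $\Delta_n\ge c_D\,n^{-1/2}(\log n)^{D-1}$ for $D\ge2$ and large $n$.

**Theorem 3.**

(a) Suppose that $|f|\le1$ for all $f\in\mathcal F$. Suppose also that, for some $\nu>2$, the covering numbers satisfy $N(\mathcal F,L^2(Q),r)\le(A/r)^\nu$ for all $r\in(0,1]$ and all finitely supported $Q$. Then
$$\Delta_n^*\le C_{A,\nu}\,n^{-1/\nu}(\log n)^{3/2}.$$
In particular, classes of sets of VC dimension $v\ge2$ have rate $n^{-1/(2v)}(\log n)^{3/2}$. Both powers of $n$ are optimal.

(b) If $\mathcal F$ consists of $d$ functions bounded by $1$, then
$$\Delta_n^*\le C\sqrt{d/n}\,\log n\,\sqrt{\log(nd)}.$$
For $C\le d\le n$, some such class has $\Delta_n\ge c\sqrt{d/n}$.

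(c) Let $\kappa(x)=\int e^{i\langle\omega,x\rangle}d\mu(\omega)$ be a real kernel on $\mathbb R^D$, with $\int(1+|\omega|^\alpha)\,d|\mu|<\infty$ for some $\alpha\in(0,2]$. For $0<h\le1$, the class $\{\kappa((\cdot-t)/h):t\in[0,1]^D\}$ satisfies
$$\Delta_n^*\le C_{\kappa,D}\,n^{-1/2}\log n\,\sqrt{\log(n/h)}.$$

Part (c) covers the Gaussian and product Epanechnikov kernels. Multiplying by $h^{-D/2}$ gives the last line of the table. This is the KMT rate, up to logarithms, in the dimensions left open in [9].

For Resende's problem we obtain a coupling of the entire trimmed-mean process. An adversary may replace $\eta n$ of the observations. Let $T_{n,k}(f)$ be the mean of the resulting values of $f$ after the $k$ largest and $k$ smallest are discarded.

**Corollary 4.** Let $p>2$ and $\sup_fP|f-Pf|^p\le1$. Suppose that $\{f-Pf:f\in\mathcal F\}$ is a VC-subgraph class of dimension at most $v$, where $v\ge2$. Let $k=\lceil C_0(\eta n+v\log n)\rceil<n/2$, with $C_0$ a large absolute constant. The clean sample can be coupled with $G_P$ so that, with probability at least $1-1/n$ and for every contamination,
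$$\sup_{f}\big|\sqrt n\,(T_{n,k}(f)-Pf)-G_Pf\big|\le C_{p,v}\Big(n^{-\frac1{2v}(1-\frac2p)}(\log n)^{3/2}+\sqrt n\,\eta^{1-1/p}\Big).$$

The lower bounds are worst-case over $P$. The powers of $\log n$ are not claimed to be optimal, and [22, 32, 7] have better ones in their settings.

### The underlying inequality

Let $\|\cdot\|$ be any norm on $\mathbb R^N$, and let $W_q$ be the associated Wasserstein distance. Write $|\cdot|$ for the Euclidean norm and $\gamma_K=\mathcal N(0,K)$. Call $K$ *admissible* for $x_1,\dots,x_m$ if $K\succeq x_ix_i^\top$ for all $i$. Equivalently, the ellipsoid $\{K^{1/2}y:|y|\le1\}$ contains every $x_i$. Put
$$\ell_q(K)=\Big(\int\|x\|^q\,d\gamma_K\Big)^{1/q},\qquad\lambda_q(x_1,\dots,x_m)=\inf_{K\text{ admissible}}\ell_q(K).$$

The function $\ell_q$ is continuous, increasing and subadditive in $K$, and $\ell_q\le C\sqrt q\,\ell_2$. Hence $\lambda_q$ is homogeneous, upper semicontinuous, and subadditive under concatenation of lists. It does not change when absolutely convex combinations of the $x_i$ are appended to the list.

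**Theorem 5.** Let $q\ge2$, and let $\xi_1,\dots,\xi_n$ be independent random vectors in $\mathbb R^N$ with finite $q$-th moments. Let $(\xi_{ij})_{i\le n}$, $j\ge1$, be independent copies of this sequence, and put
$$\Lambda_k(\xi)=\big\|\lambda_q(\xi_{ij}:i\le n,\ j\le2^k)\big\|_q,\qquad\mathcal S(\xi)=\sum_{k\ge0}2^{-k/2}(q+k+\log n)\,\Lambda_k(\xi).$$
Then $S=\sum_i(\xi_i-\mathbb E\xi_i)$ satisfies $W_q(S,\gamma_{\operatorname{Cov}S})\le C\,\mathcal S(\xi)$.

The constant does not depend on the dimension, the norm or the covariance.

The proof embeds all summands in Brownian motions running in parallel, as Eldan, Mikulincer and Zhai [16] did for the Euclidean norm. The new step is to control the quadratic variation of the error in operator norm rather than in trace. This gives bounds in every norm. A halving argument, modelled on the transference principle of discrepancy theory [25], then passes from random signs to general sums.

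## 2. Coupling two Gaussian vectors

For positive semidefinite matrices $A,B$, put
$$\delta(A,B)=\max_{|w|=1}\Big|\sqrt{w^\top Aw}-\sqrt{w^\top Bw}\Big|.$$
Each one-dimensional marginal of $\gamma_A$ can be coupled with that of $\gamma_B$ with error at most $\delta(A,B)$. The next lemma shows that one coupling achieves this in all directions. The eigenbasis in its proof appears in Fuchs and Caves [18], and a similar minimax step appears in [23].

**Lemma 6.** There are jointly Gaussian $U\sim\gamma_A$ and $U'\sim\gamma_B$ with $\operatorname{Cov}(U-U')\preceq\delta(A,B)^2I$.

*Proof.* Adding $sI$ to both matrices does not increase $\delta=\delta(A,B)$. By compactness we may therefore assume $A,B\succ0$.

The joint covariance matrices with diagonal blocks $A,B$ form a compact convex set, on which $\operatorname{Cov}(U-U')$ is affine. By the minimax theorem and continuity, it suffices to find, for each $Q\succ0$, a jointly Gaussian coupling with
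$$\operatorname{tr}\big(Q\operatorname{Cov}(U-U')\big)\le\delta^2\operatorname{tr}Q.$$

Put $A_1=Q^{1/2}AQ^{1/2}$ and $B_1=Q^{1/2}BQ^{1/2}$. The matrix
$$T=A_1^{-1/2}\big(A_1^{1/2}B_1A_1^{1/2}\big)^{1/2}A_1^{-1/2}$$
is positive definite and satisfies $TA_1T=B_1$. Thus $U'=Q^{-1/2}TQ^{1/2}U$ has law $\gamma_B$.

Let $(e_j)$ be an orthonormal eigenbasis of $T$, and put $w_j=Q^{1/2}e_j$. Then $\langle w_j,U'\rangle$ is a positive multiple of $\langle w_j,U\rangle$. Hence
$$\mathbb E\langle w_j,U-U'\rangle^2=\Big(\sqrt{w_j^\top Aw_j}-\sqrt{w_j^\top Bw_j}\Big)^2\le\delta^2|w_j|^2.$$
Sum over $j$, using $\sum_jw_jw_j^\top=Q$. ∎

The joint covariances satisfying the conclusion form a nonempty compact set, with closed graph as a function of $(A,B)$. One can therefore be selected as a Borel function of $(A,B)$.

**Lemma 7.** Let $Y_1,\dots,Y_n$ be independent random matrices of dimension at most $2n$, with $0\preceq Y_i\preceq I$. Put $A=\sum_iY_i$. Then, for $q\ge2$,
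$$\|\delta(A,\mathbb EA)\|_q\le C\sqrt{q+\log n}.$$

*Proof.* We use two inequalities from Tropp [31, Corollary 3.3 and Lemma 5.8]. For a fixed symmetric $H$ and real $\theta$,
$$\mathbb E\operatorname{tr}e^{H+\theta Y_i}\le\operatorname{tr}\exp\big(H+\log\mathbb Ee^{\theta Y_i}\big),\qquad\log\mathbb Ee^{\theta Y_i}\preceq(e^\theta-1)\mathbb EY_i.$$
Iterating gives $\mathbb E\operatorname{tr}\exp\big(\theta A-(e^\theta-1)\mathbb EA\big)\le2n$. For $|\theta|\le1$ we have $e^\theta-1\le\theta+\theta^2$. So, with probability at least $1-2ne^{-y}$,
$$\theta(A-\mathbb EA)\preceq\theta^2\,\mathbb EA+yI.$$

Let $y\ge1$, and apply this to $\theta=\pm2^{-j}$ for all integers $j$ with $1\le2^j\le\sqrt n$. The total failure probability is at most $4n^2e^{-y}$.

On the good event, take a unit vector $w$ and put $a=w^\top Aw$ and $b=w^\top(\mathbb EA)w\le n$. For all these $j$,
$$|a-b|\le2^{-j}b+2^jy.$$
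If $b\le y$, the choice $j=0$ gives $a\le3y$. If $b>y$, choose $j$ with $2^j\le\sqrt{b/y}<2^{j+1}$, which gives $|a-b|\le3\sqrt{by}$. In both cases $|\sqrt a-\sqrt b|\le3\sqrt y$.

Thus $\mathbb P(\delta(A,\mathbb EA)>3\sqrt y)\le4n^2e^{-y}$. Integrating this tail proves the lemma. ∎

## 3. Random signs

**Proposition 8.** Let $x_1,\dots,x_n\in\mathbb R^N$. Let $\epsilon_i$ be independent uniform signs and $g_i$ independent standard Gaussians. For $q\ge2$,
$$W_q\Big(\sum_i\epsilon_ix_i,\ \sum_ig_ix_i\Big)\le C(q+\log n)\,\lambda_q(x_1,\dots,x_n).$$

*Proof.* Fix an admissible $K\succ0$ and put $a_i=K^{-1/2}x_i$, so that $|a_i|\le1$. We work in the span $H$ of the $a_i$, which has dimension at most $n$. Give $H$ the norm $\|y\|_K=\|K^{1/2}y\|$. A standard Gaussian vector $g$ in $H$ satisfies $\big\|\|g\|_K\big\|_q\le\ell_q(K)$.

**Step 1: the coupling.** Let $b_1,\dots,b_n$ be independent Brownian motions, and let $\tau_i$ be the exit time of $b_i$ from $(-1,1)$. Then $\mathbb E\tau_i=1$ and $\mathbb Ee^{\tau_i/2}=1/\cos1<2$.

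The martingale $M_t=\sum_ib_i(t\wedge\tau_i)a_i$ has terminal value distributed as $\sum_i\epsilon_ia_i$. Its quadratic variation has density
$$A_t=\sum_i\mathbf 1\{t<\tau_i\}\,a_ia_i^\top.$$
Put $\bar A_t=\mathbb EA_t$ and $\delta_t=\delta(A_t,\bar A_t)$. Note that $\int_0^\infty\bar A_t\,dt=\sum_ia_ia_i^\top$.

Apply Lemma 6 to $(A_t,\bar A_t)$. By Gaussian regression, write $U'=R_tU+R_t'g$, with $g$ independent of $U$. The matrices $R_t,R_t'$ can be taken to be Borel functions of $(A_t,\bar A_t)$. With an independent Brownian motion $b'$ in $H$, define
$$G_t=\int_0^tR_s\,dM_s+\int_0^tR_s'\,db_s'.$$
Then $d\langle G\rangle_t=\bar A_t\,dt$ is deterministic. By Lévy's characterization, $G_\infty$ has the law of $\sum_ig_ia_i$. The error $Z=M-G$ satisfies
$$d\langle Z\rangle_t\preceq\delta_t^2\,I\,dt.\tag{1}$$

**Step 2: the size of $\Theta=\int_0^\infty\delta_t^2\,dt$.** Put $t_0=2\log(2n)$. Minkowski's inequality and Lemma 7 give
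$$\Big\|\int_0^{t_0}\delta_t^2\,dt\Big\|_q\le Ct_0(q+\log n).$$
For later times, use $\delta_t^2\le\operatorname{tr}A_t+\operatorname{tr}\bar A_t$. This gives
$$\int_{t_0}^\infty\delta_t^2\,dt\le E+\mathbb EE,\qquad\text{where } E=\sum_i(\tau_i-t_0)_+.$$
Since $\mathbb P(\tau_i>t_0+u)\le e^{-u/2}/n$, we have $\mathbb Ee^{E/4}\le(1+1/n)^n\le e$. Hence $\|E\|_q\le Cq$, and
$$\theta:=\|\Theta\|_q\le C(q+\log n)^2.\tag{2}$$

**Step 3: from quadratic variation to the norm.** We use a Gaussian completion argument that goes back to Maurey; see [15]. Let $L$ be a continuous martingale in $H$ with $L_0=0$ and $\langle L\rangle_\infty\preceq sI$, where $s$ is a constant. For an independent standard Gaussian $g$, the vector
$$L_\infty+(sI-\langle L\rangle_\infty)^{1/2}g$$
has law $\gamma_{sI}$. This follows by computing its characteristic function, because $\exp\big(i\langle w,L_t\rangle+\frac12w^\top\langle L\rangle_tw\big)$ is a bounded martingale. Jensen's inequality then gives
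$$\big\|\|L_\infty\|_K\big\|_q\le\sqrt s\,\ell_q(K).\tag{3}$$

We may assume $\theta>0$. For $j\ge0$, let $\sigma_j$ be the first time that $\int_0^t\delta_s^2\,ds$ reaches $4^j\theta$. Markov's inequality gives $\mathbb P(\sigma_j<\infty)^{1/q}\le4^{-j}$.

By (1), we may apply (3) to $Z$ stopped at $\sigma_0$. We may also apply it to the increment of $Z$ between $\sigma_j$ and $\sigma_{j+1}$, conditionally on $\{\sigma_j<\infty\}$. That increment vanishes off this event. Therefore
$$\big\|\|Z_\infty\|_K\big\|_q\le\sqrt\theta\,\ell_q(K)\Big(1+\sum_{j\ge0}2^{j+1}4^{-j}\Big)=5\sqrt\theta\,\ell_q(K).$$
Use (2) and take the infimum over $K$. ∎

## 4. General sums

**Lemma 9.** Let $Y_1,\dots,Y_n$ and their copies $Y_{ij}$ be as in Theorem 5. Put
$$\Sigma_k=2^{-k}\sum_{i\le n,\ j\le2^k}Y_{ij}Y_{ij}^\top,\qquad\Sigma=\mathbb E\Sigma_0.$$
Then $\|W_q(\gamma_{\Sigma_k},\gamma_\Sigma)\|_q\le C\,\mathcal S(Y)$ for every $k\ge0$.

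*Proof.* Let $m=2^k$. For each $i\le n$ and $j\le m$, exchange $Y_{ij}$ and $Y_{i,j+m}$ with probability $1/2$, independently. This preserves the law of $(\Sigma_k,\Sigma_{k+1})$.

Condition on the $2nm$ vectors before the exchanges, and fix an admissible $K\succ0$ for them. After the exchanges, $mK^{-1/2}\Sigma_kK^{-1/2}$ is a sum of $nm$ independent matrices between $0$ and $I$. They act on a subspace of dimension at most $2nm$, and the sum has mean $mK^{-1/2}\Sigma_{k+1}K^{-1/2}$.

Let $\delta$ be the distance of Section 2 between this sum and its mean. Lemma 6 gives
$$W_q(\gamma_{\Sigma_k},\gamma_{\Sigma_{k+1}})\le m^{-1/2}\,\delta\,\ell_q(K).$$
Apply Lemma 7, take the infimum over $K$, and remove the conditioning. We obtain
$$\|W_q(\gamma_{\Sigma_k},\gamma_{\Sigma_{k+1}})\|_q\le C\,2^{-k/2}\sqrt{q+k+\log n}\ \Lambda_{k+1}(Y).$$

Sum these bounds, using $\Lambda_{k+1}\le2\Lambda_k$. The remainder $W_q(\gamma_{\Sigma_l},\gamma_\Sigma)$ is at most $\|\Sigma_l-\Sigma\|_{\rm op}^{1/2}$ times a constant independent of $l$. It tends to zero in $L^q$ by the law of large numbers in $L^{q/2}$. ∎

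**Proof of Theorem 5.** Put $\Sigma=\operatorname{Cov}S$ and
$$S_k=2^{-k/2}\sum_{i\le n,\ j\le2^k}(\xi_{ij}-\mathbb E\xi_i),\qquad w_k=W_q(S_k,\gamma_\Sigma).$$
Let $\xi'$ be an independent copy of the array $\xi$, and set $Y_{ij}=(\xi_{ij}-\xi'_{ij})/\sqrt2$. Then $\Lambda_k(Y)\le3\Lambda_k(\xi)$ and $\sum_i\mathbb EY_{i1}Y_{i1}^\top=\Sigma$.

Choose between $\xi_{ij}$ and $\xi'_{ij}$ by independent signs $\epsilon_{ij}$. This shows that $S_k$ has the law of $(S'+R)/\sqrt2$, where
$$S'=2^{-(k+1)/2}\sum_{i\le n,\ j\le 2^k}(\xi_{ij}+\xi'_{ij}-2\mathbb E\xi_i),\qquad R=2^{-k/2}\sum_{i\le n,\ j\le 2^k}\epsilon_{ij}Y_{ij}.$$
The vector $S'$ has the law of $S_{k+1}$ and is determined by $(\xi,\xi')$.

Given $(\xi,\xi')$, the vector $R$ is a sum of random signs with covariance $\Sigma_k$. By Proposition 8 and Lemma 9,
$$\big\|W_q\big(\operatorname{Law}(R\mid\xi,\xi'),\gamma_\Sigma\big)\big\|_q\le C\,\mathcal S(\xi).$$
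Couple $R$ optimally with $G\sim\gamma_\Sigma$, conditionally on $(\xi,\xi')$. The conditional law of $G$ is fixed, so $G$ is independent of $S'$.

The normalized sum of two independent $\gamma_\Sigma$ vectors again has law $\gamma_\Sigma$. Hence $W_q\big((S'+G)/\sqrt2,\gamma_\Sigma\big)\le w_{k+1}/\sqrt2$, and
$$w_k\le\frac{w_{k+1}+C\,\mathcal S(\xi)}{\sqrt2}.$$
The sequence $(w_k)$ is bounded, by the Marcinkiewicz–Zygmund inequality. Iterating gives $w_0\le C\,\mathcal S(\xi)$. ∎

### Function classes

Let $\lambda_q(\mathcal F,m)$ be the supremum of $\lambda_q$ over all lists of $m$ vectors $(f(x_i))_{f\in\mathcal F_0}$, in the supremum norm, with $\mathcal F_0\subset\mathcal F$ finite. Theorem 5 gives
$$\Delta_{n,q}(\mathcal F)\le C\sum_{m\in\{n,2n,4n,\dots\}}\frac{(q+\log m)\,\lambda_q(\mathcal F,m)}{\sqrt m}.\tag{4}$$

For finite classes this is immediate. For a countable class, take couplings for increasing finite subclasses and extend each to $\mathbb R^{\mathcal F}\times\mathbb R^{\mathcal F}$ by gluing. The couplings of two fixed laws form a weakly compact set. Any limit point satisfies (4), by lower semicontinuity and monotone convergence.

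Admissible matrices come from factorizations. Suppose that $f(x_i)=\langle u_f,\phi_i\rangle$ in a Hilbert space, with $|\phi_i|\le1$. By Cauchy–Schwarz, the Gram matrix of the $u_f$ is admissible. With $g$ the isonormal Gaussian process, this gives
$$\lambda_q\le\Big\|\sup_f|\langle u_f,g\rangle|\Big\|_q.\tag{5}$$
If there are $d$ distinct vectors $u_f$, the right side is at most $C\sqrt{q+\log d}\,\max_f|u_f|$.

We will use the following standard factorization. For every $r$ there are vectors with
$$\langle\alpha_k,\psi_i\rangle=\mathbf 1\{i\le k\},\quad|\psi_i|\le1,\quad|\alpha_k|\le1+\log_2r\qquad(1\le i\le r,\ 0\le k\le r).\tag{6}$$
To see this, put $s=1+\lfloor\log_2r\rfloor$. Each $i$ lies in $s$ dyadic intervals of length at most $r$. Each set $\{1,\dots,k\}$ is a disjoint union of at most $s$ such intervals. Take the corresponding incidence vectors, multiplied by $s^{-1/2}$ and $s^{1/2}$ respectively.

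### The sequential version

Apply Theorem 5 to $\xi_i=(\mathbf 1\{i\le k\}f(X_i))_{k\le n,\,f}$ with $q=2+\log n$. Let $\Gamma$ be the Gram matrix of $\alpha_1,\dots,\alpha_n$ from (6), with $r=n$.

If $K$ is admissible for a list of evaluation vectors, then $\Gamma\otimes K$ is admissible for their sequential versions. Its $k$-th diagonal block is $|\alpha_k|^2K$. Bounding the maximum over $k$ by an $\ell^q$ sum gives
$$\ell_q(\Gamma\otimes K)\le n^{1/q}(1+\log_2n)\,\ell_q(K).$$
Therefore
$$\Delta_n^{\rm seq}(\mathcal F)\le C\log n\cdot\big(\text{right side of (4) with }q=2+\log n\big).\tag{7}$$

## 5. The lower bound

For vectors $y_1,\dots,y_n$ in a normed space, Banaszczyk's volume bound is
$$V(y_1,\dots,y_n)=\max_{\emptyset\ne I\subset\{1,\dots,n\}}\operatorname{vol}\Big\{z\in\mathbb R^I:\Big\|\sum_{i\in I}z_iy_i\Big\|\le1\Big\}^{-1/|I|}.$$
For the supremum norm, every $k\times k$ submatrix $B$ of $(y_1|\cdots|y_n)$ gives
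$$V\ge\tfrac12|\det B|^{1/k},\tag{8}$$
because $\{z:\|Bz\|_\infty\le1\}$ has volume $2^k/|\det B|$.

**Proposition 10.** Let $\mathcal F$ be finite and bounded by $1$. Let $V$ be the volume bound of at most $n$ vectors $y_i=(f(x_i))_f$. There is a law $P$ for which every coupling satisfies
$$\mathbb P\big(\sqrt n\,\|\mathbb G_n-G_P\|_{\mathcal F}\ge V/20-1\big)\ge\tfrac12.$$

*Proof.* We may assume $V>20$. Relabel a maximizing set $I$ as $\{1,\dots,m\}$, and note that $m\ge2$. Then $\|z\|_*=\|\sum_iz_iy_i\|_\infty$ is a norm on $\mathbb R^m$ whose unit ball has volume $V^{-m}$.

Let $P$ be uniform on $x_1,\dots,x_m$, and put $s=\sqrt{n/m}\ge1$. In the coordinates $z$, the process $\sqrt n\,\mathbb G_n$ is $N-s^2\mathbf 1$, with $N$ multinomial. The process $\sqrt n\,G_P$ is a Gaussian vector $\zeta$ with covariance $s^2(I-\mathbf 1\mathbf 1^\top/m)$.

By Markov's inequality, with probability at least $3/4$,
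$$\sum_{i<m}|N_i-s^2|\le4(m-1)s.$$
At most $(9es)^{m-1}$ values of $N$ satisfy this. Indeed, the unit cubes centred at their first $m-1$ coordinates lie in an $\ell_1$ ball of radius $4.5(m-1)s$.

Let $u$ be an independent uniform variable on $[0,1]$. The covariance of $(\zeta_1,\dots,\zeta_{m-1})$ has determinant $s^{2(m-1)}/m$, and $\sum_i\zeta_i=0$. So $\zeta+ue_m$ has a density on $\mathbb R^m$ bounded by $\sqrt m\,(2\pi s^2)^{-(m-1)/2}$. Also $\|ue_m\|_*\le1$.

If the coupling error is below $V/20-1$, then $\zeta+ue_m$ lies in the $\|\cdot\|_*$-ball of radius $V/20$ about $N-s^2\mathbf 1$. Each such ball has volume $20^{-m}$. The probability of this event is therefore at most
$$\tfrac14+\sqrt m\,\big(9e/\sqrt{2\pi}\big)^{m-1}20^{-m}<\tfrac12.\qquad∎$$

## 6. Proof of Theorem 1

We use the following published result. For $y_1,\dots,y_m$ in a normed space, with $m\ge2$, let
$$\operatorname{hd}=\max_{I}\min_{\epsilon\in\{\pm1\}^I}\Big\|\sum_{i\in I}\epsilon_iy_i\Big\|.$$
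Then
$$V\le\operatorname{hd}\le CV\log m,\qquad\lambda_2(y_1,\dots,y_m)\le CV(\log m)^{5/2}.\tag{9}$$
The first inequality is due to Banaszczyk [3]. The other two are the main theorems of Dadush, Nikolov, Talwar and Tomczak-Jaegermann [12], applied in the span of the $y_i$. None of the upper bounds in Theorems 2 and 3 uses (9).

By (9),
$$\lambda_q(\mathcal F,m)\le C\sqrt q\,(\log m)^{5/2}\operatorname{disc}_m(\mathcal F).$$
The upper bound now follows from (4), and the sequential statement from (7).

For the lower bound, note that $\operatorname{disc}_n(\mathcal F)$ is the supremum of the discrepancies of the finite subclasses. Proposition 10 and the inequality $\operatorname{hd}\le CV\log n$ give the claim. The two bounds together give the equivalence.

For the bootstrap it suffices, as in (4), to treat finite subclasses uniformly. Let $P_n$ be the empirical measure. The Gaussian multiplier process has the conditional law of $G_{P_n}$. Efron's process is the empirical process of $P_n$, so its conditional law is within $\Delta_n(\mathcal F)$ of that of $G_{P_n}$.

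Apply Lemma 9 to $Y_i=n^{-1/2}(f(X_i)-Pf)_f$. Here $\Sigma_0=\operatorname{Cov}_{P_n}+n^{-1}\mathbb G_n\mathbb G_n^\top$, so
$$W_2(G_{P_n},G_P)\le n^{-1/2}\|\mathbb G_n\|_{\mathcal F}+W_2(\gamma_{\Sigma_0},\gamma_\Sigma).$$
For the first term, $\big\|\|\mathbb G_n\|_{\mathcal F}\big\|_2\le\Delta_n+\Delta_2+2\sqrt2$, which is bounded. For the second, any $m$ centred evaluation vectors have $\lambda_2\le2\lambda_2(\mathcal F,m)+2$. Hence $\mathcal S(Y)=\tilde O(n^{\beta-1/2})$. ∎

## 7. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** Given $m$ points in $\mathbb R^D$, rank them in each coordinate. On these points an orthant indicator has the form
$$\prod_{l\le D}\mathbf 1\{\operatorname{rank}_l(i)\le k_l\},\qquad 0\le k_l\le m.$$
Tensor products of the vectors in (6) give a factorization with $|u_f|\le(1+\log_2m)^D$ and at most $(m+1)^D$ distinct $u_f$. By (5),
$$\lambda_q(\mathcal F,m)\le C_D(\log m)^D\sqrt{q+\log m}.$$
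The two upper bounds follow from (4) and (7).

For the almost sure statement, use independent sequential couplings on the blocks $(n_{j-1},n_j]$, where $n_j=2^{2^j}$. By Borel–Cantelli, the unnormalized error in block $j$ is $O((\log n_j)^{D+5/2})$ almost surely. These bounds grow geometrically, so their sum is of the order of the last one. Finally, $\log n_j\le2\log n$ for $n$ in block $j$.

For the lower bound we follow the determinant computation of Matoušek, Nikolov and Talwar [26]. Put $r=\lfloor n^{1/D}\rfloor$ and $m=r^D$. On the grid $\{1,\dots,r\}^D$, the orthants have incidence matrix $J^{\otimes D}$, where $J$ is the $r\times r$ triangular matrix of ones. The singular values of $J$ are
$$\Big(2\sin\frac{(2j-1)\pi}{4r+2}\Big)^{-1}\ge\frac r{\pi j},\qquad 1\le j\le r.$$
So the singular values $s_1\ge\dots\ge s_m$ of $J^{\otimes D}$ have sum at least $m(\log r/\pi)^D$.

By Cauchy–Binet, the squared $k\times k$ minors sum to at least $s_k^{2k}$. There are at most $(em/k)^{2k}$ of them. Hence (8) gives $s_k\le2eVm/k$. Summing over $k$ yields $V\ge c_D(\log n)^{D-1}$, and Proposition 10 applies. ∎

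**Proof of Theorem 3(a).** Constants here depend on $A$ and $\nu$. Fix $x_1,\dots,x_m$, with empirical measure $Q$. Let $J$ be the largest integer with $2^{J\nu}\le m$. Put $\rho=\nu/2-1>0$ and $B=2^{J\rho}$. Then
$$B\le m^{1/2-1/\nu},\qquad\sqrt m\,2^{-J}\le CB.$$

For $0\le j\le J$, choose a $2^{-j}$-net of $\mathcal F$ in $L^2(Q)$, contained in $\mathcal F$ and of size at most $C2^{j\nu}$. Let $\pi_Jf$ be a nearest point to $f$ in the finest net. Recursively, let $\pi_{j-1}f$ be a nearest point to $\pi_jf$ in the next coarser net, with a fixed rule for ties. Put $\pi_{-1}f=0$.

The set $\mathcal H_j=\{\pi_jf-\pi_{j-1}f:f\in\mathcal F\}$ has at most $C2^{j\nu}$ elements, each of $L^2(Q)$ norm at most $2^{1-j}$. Define
$$\phi_i=\big(2^{-j\rho/2}h(x_i)\big)_{j\le J,\ h\in\mathcal H_j}\ \oplus\ B^{1/2}e_i,$$
$$u_f=\big(2^{j\rho/2}\,\mathbf 1\{h=\pi_jf-\pi_{j-1}f\}\big)_{j\le J,\ h\in\mathcal H_j}\ \oplus\ B^{-1/2}\big((f-\pi_Jf)(x_i)\big)_{i\le m}.$$
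Then $\langle u_f,\phi_i\rangle=f(x_i)$. Summing geometric series gives
$$|u_f|^2\le CB,\qquad\frac1m\sum_i|\phi_i|^2\le CB.$$

The first component of $u_f$ takes at most $Cm$ values. The remainders $f-\pi_Jf$ have $L^2(Q)$ norm at most $2^{-J}$ and covering numbers at most $Cm\,r^{-\nu}$. Dudley's entropy bound and Gaussian concentration [19] therefore give
$$\Big\|\sup_f|\langle u_f,g\rangle|\Big\|_q\le C\sqrt{B(q+\log m)}.$$

At least half of the indices satisfy $|\phi_i|^2\le CB$. Rescale and apply (5) to these points. Subadditivity gives
$$\lambda_q(\mathcal F,m)\le Cm^{1/2-1/\nu}\sqrt{q+\log m}+\lambda_q(\mathcal F,\lfloor m/2\rfloor).$$
Since $\nu>2$, iterating removes the last term at the cost of a constant. Now apply (4). Haussler's bound [20] gives $\nu=2v$ for classes of sets of VC dimension $v$.

For optimality in $\nu$, take $\mathcal F=\{j^{-1/\nu}w_j:j\ge1\}$, where $w_j$ are the Walsh functions. Its covering numbers are at most $1+r^{-\nu}$. For a power of two $m\in(n/2,n]$, the first $m$ Walsh functions form a Hadamard matrix on $m$ points. So (8) gives $V\ge\frac12m^{1/2-1/\nu}$, and Proposition 10 applies.

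For optimality in $v$, take the sets $\{x\in\mathbb R^v:\langle a,x\rangle\le1\}$, which have VC dimension $v$ [14]. This class contains $\mathbb R^v$. On a finite set, every half-space agrees with a member of the class or with its complement. Alexander's lower bound for half-spaces [1] therefore gives $\operatorname{disc}_n\ge c_vn^{1/2-1/(2v)}$. Apply Theorem 1. ∎

**Proof of Theorem 3(b).** The matrix $K=dI$ is admissible, so $\lambda_q\le C\sqrt{d(q+\log d)}$. Apply (4). For the lower bound, apply (8) and Proposition 10 to a Hadamard matrix of order between $d/2$ and $d$. ∎

**Proof of Theorem 3(c).** Normalize $|\mu|$ to be a probability measure, and write $d\mu=e^{i\vartheta}d|\mu|$. View complex $L^2(|\mu|)$ as a real Hilbert space, and put
$$\phi(x)=e^{i\langle\omega,x\rangle/h+i\vartheta(\omega)},\qquad u_t=e^{i\langle\omega,t\rangle/h}.$$
These are unit vectors with $\langle u_t,\phi(x)\rangle=\kappa((x-t)/h)$. Moreover,
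$$|u_t-u_{t'}|^2\le C_\kappa\big(|t-t'|/h\big)^\alpha.$$
Dudley's bound, Gaussian concentration and (5) give $\lambda_q\le C_{\kappa,D}\sqrt{q+\log(1/h)}$. Apply (4). ∎

## 8. Proof of Corollary 4

By translation equivariance, assume $Pf=0$. Let $f_a$ denote $f$ clipped to $[-a,a]$. Put
$$\bar\eta=\eta+\frac{v\log n}n,\qquad M=\bar\eta^{-1/p},\qquad a=\min\{M,\,n^{1/(pv)}\}\ge1.$$
Each of the four probabilistic estimates below holds with probability at least $1-1/(4n)$.

**Trimming.** The sets $\{|f|>M\}$ have probability at most $\bar\eta$ and VC dimension $O(v)$. By the relative deviation inequality of Vapnik and Chervonenkis [6, Theorem 5.1], each contains at most $Cn\bar\eta\le k-\eta n$ clean observations.

All values retained by the trimmed mean then lie in $[-M,M]$. As in the bounding lemma of Oliveira and Resende [27], discarding $2k$ clipped values and altering at most $k$ gives
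$$|T_{n,k}(f)-P_nf_M|\le6kM/n,$$
where $P_n$ is the clean empirical measure. Also $|Pf_M|\le M^{1-p}$. Hence $\sqrt n\,T_{n,k}(f)$ is uniformly within $C\sqrt n\,\bar\eta^{1-1/p}$ of $\mathbb G_nf_M$.

From now on, constants depend on $p$ and $v$. Clipping does not increase the VC-subgraph dimension, so $\{f_b\}$ has uniform covering numbers at most $(Cb/r)^{2v}$ [20]. For $1\le b<b'$, the class $\{f_{b'}-f_b\}$ is thus bounded by $b'$, has variances at most $b^{2-p}$, and has covering numbers at most $(Cb'/r)^{4v}$.

**Empirical tail.** Talagrand's inequality for VC-type classes [19] gives
$$\sup_f|\mathbb G_n(f_M-f_a)|\le C\Big(a^{1-p/2}\sqrt{\log n}+\frac{M\log n}{\sqrt n}\Big).$$

**Gaussian tail.** Dudley's bound and Gaussian concentration give
$$\Big\|\sup_f|G_P(f_{2b}-f_b)|\Big\|_q\le Cb^{1-p/2}\sqrt{q+\log b}.$$
Sum over $b=a,2a,4a,\dots$ with $q=2+\log n$, and apply Markov's inequality. This yields
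$$\sup_f|G_P(f-f_a)|\le Ca^{1-p/2}\sqrt{\log n}.$$

**Coupling.** Theorem 3(a), applied to $\{f_a/a\}$, gives a coupling with
$$\sup_f|\mathbb G_nf_a-G_Pf_a|\le Ca\,n^{-1/(2v)}(\log n)^{3/2}.$$
Extend it by gluing to the sample and to the remaining coordinates of $G_P$.

It remains to add the four errors. Put $r_n=n^{-\frac1{2v}(1-\frac2p)}$. The definition of $a$ and the inequality $n\bar\eta\ge\log n$ give
$$a\,n^{-1/(2v)}\le r_n,\qquad\frac{M\log n}{\sqrt n}\le\sqrt n\,\bar\eta^{1-1/p},\qquad a^{1-p/2}\sqrt{\log n}\le r_n\sqrt{\log n}+\sqrt n\,\bar\eta^{1-1/p}.$$
Finally, $\sqrt n\,\bar\eta^{1-1/p}\le\sqrt n\,\eta^{1-1/p}+Cr_n\log n$. ∎
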